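# Finite-dimensional Chow motives beyond abelian type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kimura–O'Sullivan finite-dimensionality conjecture for hypergeometric motives of every rank, for the smooth members of the Dwork pencil in every dimension, and for all quadratic twists of the Legendre elliptic surface. This gives finite-dimensional Chow motives that are not of abelian type; to our knowledge they are the first. The proof embeds the Chow groups of a symmetric or exterior power into twisted Chow groups of a noncommutative Hilbert scheme. We then show by linear algebra that the latter vanish.

## 1. Introduction

A Chow motive $M$ is *even* if $\wedge^dM=0$ for some $d$, and *odd* if $\mathrm{Sym}^dM=0$ for some $d$. It is *finite-dimensional* if it is the sum of an even and an odd motive. Kimura [Ki] and O'Sullivan conjectured that every Chow motive is finite-dimensional.

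Cao [Cao] describes the mixed motives generated by an elliptic curve $E$ as dg modules over a commutative dga in representations of $GL_2$. His starting point is the relation $\mathrm{Sym}^3h^1(E)=0$. Iwanari [Iw] showed that such a description exists for the category generated by any finite-dimensional motives. So finite-dimensionality is what is needed to carry this Tannakian description beyond elliptic curves and abelian varieties.

**Previous results.** Kimura proved the conjecture for motives of *abelian type*, that is, for the thick rigid tensor category generated by abelian varieties. This class includes:

- Fermat hypersurfaces [SK];
- complex K3 surfaces of Picard rank at least 19 [Pe], and infinitely many families of rank 16 [FF];
- complex surfaces with $p_g=0$ that satisfy Bloch's conjecture [GP], a proof of which was recently announced [OA].

To our knowledge, every motive previously known to be finite-dimensional is of abelian type. See [Ay, §2] for a survey. For the Dwork pencil, the conjecture was known in degrees 3 and 4, and was open for the quintic threefolds.

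### Results

Let $k$ be algebraically closed and let $N\ge2$ be invertible in $k$. Fix a faithful character $\chi:\mu_N(k)\to\overline{\mathbb Q}^\times$. For a unit $\Phi$ on a $k$-scheme $Y$, let $Y[\Phi]$ be the $\mu_N$-torsor $y^N=\Phi$. Let
$$[Y,\Phi]\in DM_{gm}(k,\overline{\mathbb Q})$$
be the $\chi$-part of the motive with compact support of $Y[\Phi]$.

A **chain** of length $n$ is a function
$$\Phi(x)=\prod_{i=1}^n\prod_{s\in S_i}(x_i-s)^{a_{i,s}}\ \prod_{i=1}^{n-1}\ell_i(x_i,x_{i+1})^{b_i}.$$
Here the $S_i\subset k$ are finite sets, the exponents are integers, and $b_i\not\equiv0 \pmod N$. Each $\ell_i$ has the form $\alpha xx'+\beta x+\gamma x'+\delta$ with $\alpha\delta\ne\beta\gamma$; an example is $x-x'$. Let $\Omega\subset\mathbb A^n$ be the open set where all the $x_i-s$ and all the $\ell_i$ are nonzero.

The chain is **clean** if $\Omega$ has a smooth projective compactification with simple normal crossing boundary, such that the order of $\Phi$ along each boundary component is nonzero modulo $N$.

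**Theorem A.** *For a clean chain of length $n$, the object $[\Omega,\Phi]$ is a finite-dimensional Chow motive. It is even for $n$ even and odd for $n$ odd.*

For $a,b\in\mathbb Z^r$ and $t\in k\setminus\{0,1\}$, put
$$\mathcal H(a,b;t)=\Big[\{z\in(\mathbb A^1\setminus\{0,1\})^r:\ z_1\cdots z_r=t\},\ \ \prod_j z_j^{a_j}(1-z_j)^{b_j-a_j}\Big].$$
This is the motive of Euler's integral for ${}_rF_{r-1}$. The usual irreducibility condition is that $a_i\not\equiv b_j\pmod N$ for all $i,j$ [BH], [Ka1, Ch. 8].

**Theorem B.** *The following are finite-dimensional Chow motives.*

1. *The hypergeometric motive $\mathcal H(a,b;t)$, for all $t\neq 0,1$ and all $a,b$ satisfying the irreducibility condition.*
2. *The motive of every smooth Dwork hypersurface*
$$X_\psi:\quad x_1^N+\dots+x_N^N=N\psi\, x_1\cdots x_N\quad\text{in }\mathbb P^{N-1},$$
*for $N\geq3$, over any field in which $N$ is invertible.*
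3. *The motive of every smooth projective model of the surface $y^2=g(t)\,x(x-1)(x-t)$, for any polynomial $g\ne0$ over any field of characteristic not 2.*

**Theorem C.** *Let $N\ge5$. For all $\psi\in\mathbb Q$ outside a thin set, the motive of $X_\psi$ is finite-dimensional and is not of abelian type, even over $\mathbb C$.*

Combining Theorem B with [Iw, Theorems 1.5 and 1.6(ii)] extends the description of [Cao].

**Corollary D.** *Over a perfect field, the stable tensor category of mixed motives generated by any of the motives in Theorem B and their duals is equivalent to the category of dg modules over a commutative dga in representations of a pro-reductive group.*

We also obtain new cases of Parshin's conjecture. See [Kah] and [Gr] for earlier ones.

**Corollary E.** *Let $X/\mathbb F_q$ be either a Dwork hypersurface of odd dimension as in B(2), or a surface as in B(3). Then $K_m(X)_{\mathbb Q}=0$ for $m>0$.*

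*If $q$ is odd and $E/\mathbb F_q(t)$ is any quadratic twist of the Legendre curve, then $K_m(E)_{\mathbb Q}=0$ for $m\ge3$. Moreover $E$ satisfies Beilinson–Soulé vanishing: $H^i(E,\mathbb Q(j))=0$ for $i\le0<j$.*

We do not prove the Kimura–O'Sullivan conjecture in general, and we do not construct a motivic $t$-structure.

**Method and credits.** We replace each $x_i$ by a $d\times d$ matrix and each factor of $\Phi$ by a determinant. Section 3 shows that the twisted Chow groups of the resulting space vanish for large $d$, provided $S_n$ is large. Section 4 finds the Chow groups of the $d$-th symmetric or exterior power inside them. Section 5 removes the condition on $S_n$ by specialization.

Section 4 is suggested by cohomological integrality in Donaldson–Thomas theory [DM], and its intersection calculation is in the style of [dCM]. Discarding strata on which a torus acts through a nontrivial character is familiar from rigid automorphic forms [HNY]. The covering used for the Dwork pencil follows Terasoma's treatment of the multiplication formula [Te].

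## 2. Null schemes

Schemes are of finite type, locally closed subsets carry the reduced structure, and Chow groups have coefficients in $\overline{\mathbb Q}$.

For a scheme $Y$ with a unit $\Phi$, let $A(Y)$ be the $\chi$-eigenspace of $CH_*(Y[\Phi])$. Schemes over $Y$ carry the pulled-back unit. Call $Y$ **null** if $A(Y_K)=0$ for every algebraically closed extension $K$ of the base field.

**Lemma 2.1.**

1. *An open subset of a null scheme is null. If a closed subset of $Y$ and its complement are null, so is $Y$. If $Y'\to Y$ is proper and surjective and $Y'$ is null, so is $Y$.*
2. *If all geometric fibres of a morphism $Y\to B$ are null, so is $Y$.*
3. *Let $\Phi'$ be a unit on $B$ and $a\not\equiv0\pmod N$. Then $\mathbb G_m\times B$ with the unit $z^a\Phi'$ is null.*
4. *Let $G$ be projective. Let $f:Y\times G\to\mathbb R$ take finitely many values, with every set $\{f\le a\}$ closed. Suppose that for every geometric point $U$ of $G$ and every $a$, the set*
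$$Y(U,a)=\{y:\ f(y,U)=a=\min f(y,\cdot)\}$$
*is null. Then $Y$ is null.*

*Proof.* (1) Use the localization sequence and the surjectivity of proper surjective push-forward with rational coefficients.

(2) Chow groups with rational coefficients inject under algebraic field extensions. So any class vanishes over a generic point of $B$, and hence over a nonempty open subset. Conclude by localization and noetherian induction.

(3) By (2) we may assume that $B$ is a point. The cover consists of $\gcd(a,N)$ copies of $\mathbb G_m$. Its $CH_0$ vanishes, and $\mu_N$ acts on its $CH_1$ through a proper quotient. Since $\chi$ is faithful, the $\chi$-part is zero.

(4) The sets $\{y:\min f(y,\cdot)\le a\}$ are closed. By (1) it suffices to treat each level set $Y_a$ of the minimum. The closed subset $\{f\le a\}$ of $Y_a\times G$ maps properly onto $Y_a$. Its fibres over $G$ are the $Y(U,a)$. Apply (2) and (1). ∎

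Below, to **fix** some data means to apply (2) to the morphism recording those data. We keep writing $k$ for the algebraically closed field over which the fibre is defined.

## 3. A vanishing theorem for matrices

Take a chain of length $n\ge2$, not necessarily clean, and a vector space $V$ of dimension $d$. For endomorphisms put $\ell(X,X')=\alpha XX'+\beta X+\gamma X'+\delta$.

Let $R\subset\mathrm{End}(V)^n$ be the open set where all $X_i-s$ $(s\in S_i)$ and all $\ell_i(X_i,X_{i+1})$ are invertible. It carries the unit
$$\Phi_d=\prod_{i,s}\det(X_i-s)^{a_{i,s}}\ \prod_i\det\ell_i(X_i,X_{i+1})^{b_i}.$$
We call these determinants *point factors* and *edge factors*. Let $T\subset R\times V$ be the open set of $(X_1,\dots,X_n,v)$ such that $v$ generates $V$ under the $X_i$.

Define
$$c_0=0,\quad c_1=1,\quad c_{i+1}=c_{i-1}+(|S_i|+2)c_i\quad(1\le i<n),$$
and put
$$c=c_n,\qquad L=2c+(2c+3)^c,\qquad D=(2c+3)^c+c(|S_n|+1).$$
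**The number $L$ does not depend on $S_n$.**

**Proposition 3.1.** *Suppose that $a_{n,s}\not\equiv0\pmod N$ for at least $L$ points $s\in S_n$. Then $T$ is null for $d\ge3D+2$.*

### 3.1. Almost invariant subspaces

For $X\in\mathrm{End}(V)$ and a subspace $U\subset V$, put
$$W_X(U)=\{u\in U: Xu\in U\},\qquad m_X(U)=\dim U/W_X(U)=\dim(U+XU)/U.$$
The condition $m_X(U)\le a$ is closed in $(X,U)$.

A function $f$ on subspaces is *submodular* if
$$f(U\cap U')+f(U+U')\le f(U)+f(U').$$
The function $\dim(U+XU)$ is submodular, and hence so is $m_X$. Any concave function of $\dim U$ is submodular. For fixed $U_0$, so is
$$\mathrm{dist}(U,U_0)=\dim(U+U_0)-\dim(U\cap U_0).$$

A **$U$-move** replaces $X$ by $X+\varphi$, where $\varphi(U)=0$ and $\varphi(V)\subset U$.

**Lemma 3.2.**

(a) *Let $g$ be submodular on a family of subspaces closed under sums and intersections. Let $f_X=\theta m_X+g$ with $\theta>0$. If $U$ minimizes $f_X$, then after any $U$-move it is still a minimizer, with the same value.*

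(b) *Let $S\subset k$ be finite. For $s\in S$, let $\lambda_s$ be a nonzero linear form on $U$ that vanishes on $(X-s)W_X(U)$. Put $U'=\bigcap_s\ker\lambda_s$. Then $m_X(U')\le m_X(U)$. The inequality is strict if $\dim U/U'<|S|$.*

(c) *Suppose $X-s$ is invertible for all $s$ in a finite set $S$. Let $u\in U$, $z_s=(X-s)^{-1}u$, and $U'=U+\sum_s kz_s$. If the family of those $z_s$ not in $U$ is linearly dependent modulo $U$, then $m_X(U')<m_X(U)$.*

*Proof.* (a) A $U$-move does not change $m_X$ on subspaces that contain $U$ or are contained in $U$. So for any $U'$ in the family,
$$f_{X+\varphi}(U')\ge f_X(U'\cap U)+f_X(U'+U)-f_X(U)\ge f_X(U)=f_{X+\varphi}(U).$$

(b) Write $W=W_X(U)$. For $z\in W$ we have $\lambda_s(Xz)=s\lambda_s(z)$. Hence $W\cap U'\subset W_X(U')$, and
$$m_X(U')\le\dim U'/(W\cap U')\le\dim U/W.$$
If equality holds throughout, then $W/(W\cap U')\cong U/U'$. So $X$ induces an endomorphism of $U/U'$. The $\lambda_s$ are eigenvectors of its transpose with distinct eigenvalues. Thus $\dim U/U'\ge|S|$.

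(c) Put $U^+=U+XU$. Since $Xz_s=u+sz_s$, we have $U'+XU'=U^++U'$. Therefore
$$m_X(U')=\dim U^+/(U^+\cap U').$$
This is smaller than $m_X(U)$ unless $U^+\cap U'=U$. In that case $X$ induces an endomorphism of $U'/U\cong(U'+U^+)/U^+$. The nonzero classes of the $z_s$ are then eigenvectors with distinct eigenvalues, so they are independent. ∎

### 3.2. Perturbations of rank one

Every factor of $\Phi_d$ that involves $X=X_i$ has the form $\det(XP-Q)$. For a point factor, $P=1$ and $Q=s$. For the edge to a neighbour $j=i\pm1$, the pair $(P,Q)$ is obtained from $(1,X_j)$ by an invertible $2\times2$ scalar matrix.

For $j=i-1$, this uses that $\det\ell(X,X')$ is unchanged when $XX'$ is replaced by $X'X$. That is clear if $\alpha=0$. Otherwise it follows from $\det(AB+\lambda)=\det(BA+\lambda)$, applied to $A=\alpha X+\gamma$ and $B=\alpha X'+\beta$.

For $u\in V$ and $w\in V^*$ we have
$$\frac{\det((X+u\otimes w)P-Q)}{\det(XP-Q)}=1+w\big(P(XP-Q)^{-1}u\big).\tag{1}$$
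Given a subspace $U$, attach to the factor the subspace
$$K=\{u\in U: P(XP-Q)^{-1}u\in U\}=U\cap\{XPz-Qz: Pz\in U\}.$$
It depends on $X$ only through $X|_U$.

Write $m_i=m_{X_i}$. For a point factor, $K=(X-s)W_X(U)$ has codimension $m_i(U)$ in $U$. For the edge to $j$,
$$|\dim U/K-m_j(U)|\le m_i(U).\tag{2}$$
To see this, consider the spaces
$$\{z:Pz\in U,\ XPz-Qz\in U\}\cong K,\qquad \{z:Pz\in U,\ Qz\in U\}=W_{X_j}(U).$$
The condition $XPz\in U$ cuts out the same subspace in both, and it has codimension at most $m_i(U)$ in each.

We call a set of tuples *stable* under certain moves if it contains the result of each such move that lies in $R$.

**Lemma 3.3.** *Let $\Sigma\subset R$ be locally closed. Suppose that $X_i|_U$ and all $X_l$ with $l\ne i$ are constant on $\Sigma$, and that $\Sigma$ is stable under $U$-moves of $X_i$. Let $\{j,j'\}=\{i-1,i+1\}$, and set $m_0=m_{n+1}=0$. If*
$$m_j(U)>m_{j'}(U)+(|S_i|+2)\,m_i(U),$$
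*then $\Sigma$ is null.*

*Proof.* By (2), the space $K$ of the edge to $j$ has codimension at least $m_j(U)-m_i(U)$. The spaces $K$ of all the other factors involving $X_i$ have an intersection of codimension at most $m_{j'}(U)+(|S_i|+1)m_i(U)$, which is smaller. Choose $u$ in this intersection but not in the first space.

Fix $X_i$ modulo $ku$. A nonempty fibre consists of all $X_i+u\otimes w$ with $w(U)=0$ that give points of $R$. By (1), only the edge factor to $j$ varies on this fibre, and it is a nonconstant affine function of $w$. Its exponent is nonzero modulo $N$. Apply Lemma 2.1(3). ∎

### 3.3. Proof of Proposition 3.1

**Step 1: reduction to the case where $v$ is cyclic for $X_1$.** Let $T^0\subset T$ be the open set where $k[X_1]v=V$.

Filter $T\setminus T^0$ by the dimension of $U=k[X_1]v$, which is semicontinuous. On each stratum fix $v$, $U$ and all $X_l|_U$. We have $m_1(U)=0$. Some $m_l(U)$ is positive, because $v$ generates $V$. Let $i+1$ be the first such index, and fix all $X_l$ with $l\ne i$.

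A $U$-move of $X_i$ does not change $k[X_1]v$. It also does not change which subspaces containing $U$ are invariant, so $v$ still generates $V$. Thus Lemma 3.3 applies with $j=i+1$, and $T\setminus T^0$ is null.

**Step 2: bounding the numbers $m_i$.** On $T^0$ put
$$U_0=\langle v,X_1v,\dots,X_1^Dv\rangle.$$
Then $m_1(U_0)=1$. Let $T^b\subset T^0$ be the closed set where $m_i(U_0)\le c_i$ for all $i$.

On $T^0\setminus T^b$ fix $v$, $U_0$ and all $X_l|_{U_0}$. Let $i+1$ be the first index with $m_{i+1}(U_0)>c_{i+1}$, and fix all $X_l$ with $l\ne i$. As in Step 1, $U_0$-moves preserve $U_0$ and the condition $k[X_1]v=V$. By the definition of $c_{i+1}$, Lemma 3.3 applies. So $T^0\setminus T^b$ is null.

**Step 3: an invariant subspace near $U_0$.** Let $T_1\subset T^0$ be the closed set where $X_n$ has an invariant subspace $U$ with $\mathrm{dist}(U,U_0)\le D$. We show that $T_1$ is null.

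Such a $U$ is not invariant under $X_1$. Indeed, it meets $U_0$ nontrivially, so it contains $h(X_1)v$ for some nonzero polynomial $h$ of degree at most $D$. Invariance would give $\dim U\ge d-D\ge2D+2$. But $\dim U\le\dim U_0+D=2D+1$.

Fix $v$ and $X_1$. Apply Lemma 2.1(4), with $G$ the union of the Grassmannians of $V$, to
$$f(U)=(D+1)m_n(U)+\mathrm{dist}(U,U_0).$$
This reduces us to the set of tuples for which a given $U$ minimizes $f$, with a given value at most $D$. This set is stable under $U$-moves of any $X_i$ with $i\ge2$. For $i<n$ that is clear, and for $i=n$ it is Lemma 3.2(a).

Fix all $X_l|_U$. We have $m_n(U)=0$ and $m_1(U)>0$. So there is an $i\ge2$ with $m_{i-1}(U)>0$ and $m_i(U)=\dots=m_n(U)=0$. Fix all $X_l$ with $l\ne i$, and apply Lemma 3.3 with $j=i-1$.

**Step 4: the remaining case.** For $U\subset U_0$ put
$$f_1(U)=m_n(U)+\log_{2c+3}(1+\dim U_0/U).$$
Let $T_2\subset T^0$ be the closed set where $m_{n-1}(U_0)\le c$ and $\min f_1\le c$. It contains $T^b$. We show that $T_2\setminus T_1$ is null.

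Fix $v,X_1,\dots,X_{n-1}$, and write $X=X_n$. By Lemma 2.1(4), we may prescribe a minimizer $U_1\subset U_0$ of $f_1$, together with its value. Applying that lemma again, we may prescribe a minimizer $U_2$ of
$$f_2(U)=m_n(U)+\frac{\dim U/U_1}{|S_n|+1}\qquad(U\supset U_1),$$
together with its value. Let $\Sigma$ be the set of all $X$, giving points of $R$, that have these minimizers and values. We must show that $\Sigma\setminus T_1$ is null.

Put $\kappa=\dim U_0/U_1$. From $f_1(U_1)\le c$ and $f_2(U_2)\le f_2(U_1)$ we get
$$m_n(U_1)\le c,\qquad\kappa<(2c+3)^c,\qquad\dim U_2/U_1\le c(|S_n|+1).$$
Hence $\mathrm{dist}(U_2,U_0)\le D$. The number $m_n(U_2)$ is constant on $\Sigma$. If it is zero, then $\Sigma\subset T_1$ and there is nothing to prove. So assume $m_n(U_2)>0$. We show that $\Sigma$ itself is null.

Fix $X|_{U_2}$. This determines $W_1=W_X(U_1)$ and $W_2=W_X(U_2)$. It also determines the subspace $K\subset U_1$ attached to $U_1$ and the edge factor. We have $m_{n-1}(U_1)\le m_{n-1}(U_0)+\kappa\le c+\kappa$. So (2) gives
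$$\dim U_1/K\le2c+\kappa<L.$$

*Claim 1. There is an $s_0\in S_n$ with $a_{n,s_0}\not\equiv0$ and $K+(X-s_0)W_1=U_1$.*

Otherwise, for each of $L$ points $s$ with nonzero exponent, choose a nonzero form $\lambda_s$ on $U_1$ vanishing on $K+(X-s)W_1$. Their common kernel $U'$ contains $K$. Lemma 3.2(b) gives $m_n(U')\le m_n(U_1)-1$. On the other hand,
$$\frac{1+\dim U_0/U'}{1+\kappa}\le\frac{1+2\kappa+2c}{1+\kappa}<2c+3.$$
Thus $f_1(U')<f_1(U_1)$, a contradiction.

*Claim 2. We have $U_1+(X-s_0)W_2=U_2$.*

Otherwise, take a hyperplane $U'\subset U_2$ containing the left side. Lemma 3.2(b) gives $m_n(U')\le m_n(U_2)$. So $f_2(U')<f_2(U_2)$, a contradiction.

Since $W_1\subset W_2$, the two claims give $K+(X-s_0)W_2=U_2$. As $W_2\ne U_2$, we can choose
$$u\in K\setminus(X-s_0)W_2.$$

Fix $X$ modulo $ku$. If $w(U_2)=0$, then adding $u\otimes w$ to $X$ is both a $U_1$-move and a $U_2$-move. By Lemma 3.2(a), a nonempty fibre therefore consists of all $X+u\otimes w$ with $w(U_2)=0$ that give points of $R$.

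Put $z_s=(X-s)^{-1}u$ for $s\in S_n$. The edge factor is constant on the fibre, because $u\in K$. By (1), the unit on the fibre is a constant times
$$\prod_{s\in S_n}(1+w(z_s))^{a_{n,s}}.$$

We have $z_{s_0}\notin U_2$. Otherwise $Xz_{s_0}=u+s_0z_{s_0}\in U_2$, which would give $u\in(X-s_0)W_2$.

The $z_s$ not in $U_2$ are independent modulo $U_2$. Otherwise, by Lemma 3.2(c), adjoining them to $U_2$ would lower $m_n$ by at least one, while raising the dimension by at most $|S_n|$. This would lower $f_2$.

So $1+w(z_{s_0})$ is a coordinate on a factor $\mathbb G_m$ of the fibre, and the other factors of the unit do not depend on it. By Lemma 2.1(3), the fibre is null. Hence $\Sigma$ is null, and so is its open subset $\Sigma\setminus T_1$.

**Conclusion.** The sets $T_1$ and $T_2\setminus T_1$ are null. So is $T^0\setminus(T_1\cup T_2)$, which is open in $T^0\setminus T^b$. Hence $T^0$ is null, and by Step 1 so is $T$. ∎

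## 4. From matrices to symmetric and exterior powers

The group $GL(V)$ acts freely on $T$. The quotient $H$ is an open subset of the noncommutative Hilbert scheme. We use the following standard facts [King], [Re]:

- $H$ is smooth and quasi-projective, of dimension $(n-1)d^2+d$.
- $T$ is the frame bundle of a rank $d$ vector bundle $\mathcal V$ on $H$.
- The map from $H$ to the affine quotient $R/\!/GL(V)$ is projective.

The unit $\Phi_d$ descends to $H$. Give $\Omega^d$ the unit $\Phi(x^{(1)})\cdots\Phi(x^{(d)})$. The symmetric group $\mathfrak S_d$ acts on the associated cover, fixing the coordinate $y$. Put $\varepsilon=\mathrm{sgn}^{\,n-1}$.

**Proposition 4.1.** *For every smooth variety $B$, the operator $\sum_{\sigma\in\mathfrak S_d}\varepsilon(\sigma)\sigma$ on $A(\Omega^d\times B)$ factors through $A(H\times B)$.*

*Proof.* Let $q:Z\to H$ parametrize complete flags in $\mathcal V$ that are invariant under all the $X_i$. This map is projective. The eigenvalues on the successive quotients define a map $p:Z\to\Omega^d$.

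The scheme $Z$ is the free quotient, by a Borel subgroup, of an open subset of the space of triangular tuples with a vector. So $p$ is smooth of relative dimension
$$\nu=(n-1)\binom d2,\qquad\text{and}\qquad\dim H=nd+2\nu.$$
A triangular tuple has the same invariants as its diagonal part. So the proper map $Z\to R/\!/GL(V)$ factors through $p$, and $p$ is proper.

The units on $H$ and $\Omega^d$ have the same pull-back to $Z$. Hence $p$ and $q$ lift to the covers. The covers are étale, so we may compute intersection multiplicities without them. We also omit the factor $B$. We show that
$$p_*q^*q_*p^*=(-1)^\nu\sum_\sigma\varepsilon(\sigma)\sigma.\tag{3}$$

The refined intersection of $Z$ with itself over $H$ lies in $CH_{nd}(Z\times_HZ)$. Let $\Gamma$ be its push-forward under $p\times p$. Refined Gysin maps commute with proper push-forward and with one another [Fu, Ch. 6 and §8.1]. So the left side of (3) is the action of the correspondence $\Gamma$.

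By the Jordan–Hölder theorem, $p\times p$ maps $Z\times_HZ$ into the union of the graphs of the permutations. These graphs are irreducible of dimension $nd$. So $\Gamma$, as a class on this union, is a linear combination of them. We may compute its coefficients over the dense open set $\Omega^d_{\rm reg}$ where the $d$ points have distinct first coordinates.

Let $H'\to H$ be the étale map parametrizing points where $X_1$ has distinct eigenvalues, together with a numbering of these eigenvalues. On $H'$ the bundle $\mathcal V$ is a sum of eigenlines $\mathcal L_1,\dots,\mathcal L_d$. The space $H'$ is a free quotient by $\mathbb G_m^d$ of an open subset of an affine space. The coordinates of that affine space are:

- the eigenvalues of $X_1$;
- the entries $X_i^{ba}:\mathcal L_a\to\mathcal L_b$ for $i\ge2$;
- the components of $v$.

Every invariant flag is now a coordinate flag. Thus $H'\times_HZ$ is the disjoint union, over total orders $\prec$ on $\{1,\dots,d\}$, of the subvarieties
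$$Z_\prec=\{X_i^{ba}=0\text{ whenever }b\prec a\}\subset H'.$$
For the standard order we have $Z_<\cong p^{-1}(\Omega^d_{\rm reg})$. Let $\sigma$ be the permutation relating $<$ and $\prec$. Its coefficient in $\Gamma$ is the degree of $Z_<\cdot Z_\prec$ on a fibre $F$ of $Z_<\cap Z_\prec\to\Omega^d_{\rm reg}$.

Let $\Pi$ be the set of pairs $(a,b)$ with $a<b$ and $a\prec b$, and put
$$\mathcal E=\bigoplus_{(a,b)\in\Pi}\mathrm{Hom}(\mathcal L_a,\mathcal L_b)^{\oplus(n-1)}.$$
On $Z_<\cap Z_\prec$, the off-diagonal entries that remain free are the $X_i^{ba}$ with $(a,b)\in\Pi$. So the intersection is smooth, and $F$ is smooth and projective of dimension $\operatorname{rank}\mathcal E$.

The equations common to $Z_<$ and $Z_\prec$ are the opposite entries $X_i^{ab}$ with $(a,b)\in\Pi$. So the excess bundle is $\mathcal E^\vee$.

The free entries form a section of $\mathcal E$ on $F$. It vanishes transversally at exactly one point: the diagonal tuple, with all components of $v$ nonzero. By the excess intersection formula, the coefficient of $\sigma$ is
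$$\int_Fc_{\rm top}(\mathcal E^\vee)=(-1)^{(n-1)|\Pi|}=(-1)^\nu\varepsilon(\sigma).$$
The last equality holds because $|\Pi|$ is $\binom d2$ minus the number of inversions of $\sigma$. This proves (3). ∎

## 5. Proof of Theorem A

For $n=1$ the motive is a summand of $h^1$ of a curve, and the result is in [Ki]. Assume $n\ge2$.

Let $Y=\Omega[\Phi]$, and let $e_\chi$ be the idempotent of $\chi$. The element
$$e_d=\frac1{d!}\sum_\sigma\varepsilon(\sigma)\,\sigma\circ e_\chi^{\otimes d}$$
is a linear combination of automorphisms of $Y^d$. Let $[e_d]\in CH_{nd}(Y^d\times Y^d)$ be the corresponding combination of graphs.

**Proposition 5.1.** *For every chain, clean or not, $[e_d]=0$ for large $d$.*

*Proof.* First assume the hypothesis of Proposition 3.1. Then $A(T\times B)=0$ for every $B$, by Lemma 2.1(2).

The frame bundle $T\to H$ is a tower of complements of subbundles in vector bundles. At each stage, pull-back on Chow groups is surjective. Its kernel is the image of a Chern class operator of positive degree, which is nilpotent. Descending the tower gives $A(H\times B)=0$.

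The $\chi^{\otimes d}$-eigenspace of $CH_*(Y^d\times B)$ is $A(\Omega^d\times B)$, compatibly with $\mathfrak S_d$. By Proposition 4.1, $e_d$ annihilates $CH_*(Y^d\times B)$ for smooth $B$. Take $B=Y^d$ and apply this to the diagonal. We get $[e_d]=0$.

For a general chain, choose distinct $\gamma_1,\dots,\gamma_L\in k^\times$ and put
$$\Phi_\tau=\Phi\cdot\prod_{l=1}^L(1-\tau\gamma_lx_n).$$
The corresponding covers $Y_\tau$ form a smooth family over the $\tau$-line, with $Y_0=Y$.

Over $\overline{k(\tau)}$, the function $\Phi_\tau$ is a constant times a chain. This chain has the same sets $S_1,\dots,S_{n-1}$, hence the same $L$. It has $L$ new points of exponent 1 in $S_n$. So $[e_d]$ vanishes on the generic fibre for large $d$.

On the total space, $[e_d]$ is therefore represented by a cycle supported on finitely many fibres. Gysin restriction to $\tau=0$ kills such a cycle. It also sends the family of graphs to the graphs on $Y^d\times Y^d$. Hence $[e_d]=0$. ∎

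Now let the chain be clean, with compactification $\overline\Omega$ and boundary components $D_j$. We use Kawamata's covering construction [KMM, Theorem 1-1-1].

Choose a line bundle $\mathcal A$ such that every $\mathcal A^N(-D_j)$ is very ample. For each $j$ choose $n$ general divisors $C_{j,1},\dots,C_{j,n}$ in its linear system. Together with the $D_j$, they form a simple normal crossing divisor.

Extract $N$-th roots of $\Phi$ and of the equations of all the $D_j+C_{j,l}$, and normalize. This gives a finite cover $X\to\overline\Omega$, possibly disconnected. A product $G$ of copies of $\mu_N$ acts on it.

At any point of $D_j$, at least one $C_{j,l}$ is absent. So, étale locally, the cover extracts $N$-th roots of the local equations of all branch components through the point. Hence $X$ is smooth and projective.

Let $\rho$ be the character of $G$ given by $\chi$ on the factor corresponding to $\Phi$. If $X^\circ$ is the preimage of $\Omega$, then $X^\circ/\ker\rho=Y$.

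A generator of the inertia group of $D_j$ fixes the preimage of $D_j$ pointwise. By cleanness, $\rho$ is nontrivial on this generator. So the boundary contributes nothing to $\rho^{\pm1}$-eigenspaces. This holds for motives with compact support, and also for Chow groups after taking the product with any scheme.

It follows that $[\Omega,\Phi]$ is the Chow motive $M=(X,e_\rho)$. It also follows that restriction to $(X^\circ)^{2d}$ is injective on the eigenspace of $CH_*(X^{2d})$ containing the projector
$$\frac1{d!}\sum_\sigma\varepsilon(\sigma)\,\sigma\circ e_\rho^{\otimes d}.$$
The restriction of this projector is a scalar multiple of the pull-back of $[e_d]$. So the projector vanishes for large $d$. Its image is $\mathrm{Sym}^dM$ for $n$ odd and $\wedge^dM$ for $n$ even. ∎

## 6. Proof of Theorem B

### 6.1. Hypergeometric motives

The case $r=1$ is trivial. For $r\ge2$, use the coordinates $x_i=z_1\cdots z_i$, with $x_0=1$ and $x_r=t$. Then $1-z_j=(x_{j-1}-x_j)/x_{j-1}$. So the unit is a constant times a chain of length $r-1$, whose edge exponents are of the form $b_j-a_j\not\equiv0$. We check that this chain is clean.

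The variety $\{\prod z_j=t\}$ is a torus with cocharacter lattice $\{\xi\in\mathbb Z^r:\sum\xi_j=0\}$. The hyperplanes $\xi_j=0$ define a projective fan whose rays are spanned by the vectors $e_i-e_j$. Choose a projective simplicial refinement with the same rays [CLS, Proposition 11.1.7].

Any independent set of vectors $e_i-e_j$ extends to a lattice basis, since a forest extends to a spanning tree. So the toric variety is smooth. Each $z_j$ extends to a morphism from it to $\mathbb P^1$.

The divisors $z_j=1$ and the toric boundary have simple normal crossings. Indeed, on a boundary orbit, the $z_j$ that are not identically $0$ or $\infty$ form part of a system of torus coordinates. On the open orbit, any $r-1$ of the $z_j$ are coordinates, and not all $r$ can equal 1 because $t\ne1$.

The order of the unit is $b_j-a_j$ along $z_j=1$. It is $a_i-b_j$ along the divisor of the ray $e_i-e_j$. All these orders are nonzero modulo $N$. Theorem A now gives B(1).

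### 6.2. Cutting and pasting

Let $\mathcal F\subset DM_{gm}(k,\overline{\mathbb Q})$ be the thick triangulated subcategory generated by the finite-dimensional Chow motives. It is closed under tensor products and duals. It contains $[C,\Phi]$ whenever $\dim C\le1$.

We use the standard properties of motives with compact support and rational coefficients [CD]: localization triangles, the Künneth formula, and the fact that a finite quotient gives the invariant summand. In particular, the motive of an abelian torsor is the sum of the twisted motives of its base.

**Lemma 6.1.** *A Chow motive that lies in $\mathcal F$ is finite-dimensional.*

*Proof.* For Chow motives, $\mathrm{Hom}(M,M'[i])=0$ when $i>0$. Finite-dimensional motives are closed under sums and summands. By [Bo, Theorem 4.3.2 and Proposition 5.2.2], they therefore form the heart of a bounded weight structure on $\mathcal F$.

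A Chow motive in $\mathcal F$ has no nonzero maps to objects of positive weight, and receives none from objects of negative weight. So it lies in the heart. ∎

It suffices to prove B(2) and B(3) over an algebraically closed field, with coefficients in $\overline{\mathbb Q}$. Indeed, motives of smooth hypersurfaces and of surfaces [Mu] split over the base field into summands with cohomology in one degree. If such a summand becomes finite-dimensional after extension of scalars, it becomes even or odd [Ki, §7]. The vanishing of a symmetric or exterior power then descends.

**Proof of B(3).** Take $N=2$. We may assume that $g$ is squarefree. The branch divisor in $\mathbb P^1\times\mathbb P^1$ consists of the lines $x=0,1,\infty$, the diagonal, and an odd number of lines $t=\text{const}$.

Change the coordinate $t$ so that one of these last lines is at infinity. Up to squares, the function is now a chain of length 2, and $\Omega$ is the complement of the branch divisor.

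The branch divisor has normal crossings except at ordinary triple points. Blowing these up produces divisors along which the order is odd. So the chain is clean, and $[\Omega,\Phi]\in\mathcal F$. Also $[\Omega,1]\in\mathcal F$, since $\Omega$ is a rational surface.

A smooth projective model differs from $\Omega[\Phi]$ by curves and points. So its motive lies in $\mathcal F$, and Lemma 6.1 applies. ∎

**Lemma 6.2.** *For $t\ne0,1$ and all $a,b\in\mathbb Z^r$, we have $\mathcal H(a,b;t)\in\mathcal F$.*

*Proof.* Use induction on $r$. The cases $r\le2$ concern points and curves. By B(1), we may assume that $a_i\equiv b_j$ for some $i,j$. Adding one integer to all entries of $a$ and $b$ multiplies the unit by a constant. So we may assume $a_i=b_j=0$.

If $i=j$, the variable $z_i$ does not occur in the unit. Allowing $z_i=1$ gives a product of curves with a product unit. The added locus is hypergeometric in $r-1$ variables.

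If $i\ne j$, say $a_1=b_2=0$, put $s=z_1z_2$. The first two factors of the unit become
$$s^{a_2}(1-z_1)^{b_1}(z_1-s)^{-a_2}.$$
Enlarge the variety by allowing $z_1=0$. The added locus is a product of curves with a product unit.

In the enlarged variety, the locus $s=1$ is a curve times a hypergeometric variety in $r-2$ variables. On the locus $s\ne1$, substitute $z_1=s+(1-s)w$. The displayed expression becomes, up to sign,
$$s^{a_2}(1-s)^{b_1-a_2}\cdot(1-w)^{b_1}w^{-a_2}.$$
So this locus is a curve times a hypergeometric variety in $r-1$ variables. Localization completes the induction. ∎

### 6.3. The Dwork pencil

Fermat hypersurfaces have finite-dimensional motives [SK], [Ki]. This covers $\psi=0$. For $\psi\neq0$, smoothness means $\psi^N\ne1$.

The locus $\prod x_i=0$ in $X_\psi$ is a union of Fermat hypersurfaces whose intersections are again Fermat hypersurfaces. So its motive is in $\mathcal F$.

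Put $\lambda=(N\psi)^{-N}$ and
$$\Delta=\{u\in\mathbb G_m^N:\ \textstyle\sum u_i=1,\ \prod u_i=\lambda\}.$$
Under $u_i=x_i^N/\sum_j x_j^N$, the rest of $X_\psi$ is open and closed in the $\mu_N^N/\mu_N$-torsor over $\Delta$ that extracts roots of the ratios $u_i/u_j$. By Lemma 6.1, it suffices to prove
$$[\Delta,\textstyle\prod u_i^{a_i}]\in\mathcal F\qquad\text{whenever }\sum a_i\equiv0\pmod N.\tag{4}$$

Let $I=\{i:a_i\not\equiv0\}$, and take $a_i=0$ for $i\notin I$. Consider
$$Y=\{(u,z)\in\mathbb G_m^N\times(\mathbb A^1\setminus\{0,1\})^I:\ \textstyle\sum u_i=1,\ \prod u_i\prod z_i=\lambda\},$$
with the unit $\Psi=\prod_{i\in I}\big(z_i/(1-z_i)\big)^{a_i}$.

**First, $[Y,\Psi]\in\mathcal F$.** Index the coordinates of $u$ by $\zeta\in\mu_N$. The formula $u_\zeta=\zeta P(\zeta)/N$ identifies monic polynomials $P$ of degree $N-1$ with the hyperplane $\sum u_\zeta=1$. If $P$ has roots $w_1,\dots,w_{N-1}$, then
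$$\prod_\zeta u_\zeta=N^{-N}\prod_j(1-w_j^N).$$
Thus $Y$ is the quotient by $\mathfrak S_{N-1}$ of the variety
$$\prod_j(1-w_j^N)\prod_{i\in I}z_i=\psi^{-N}.$$
Stratify this variety according to which $w_j$ vanish. Each nonempty stratum is an abelian torsor over a hypergeometric variety, whose coordinates are the $z_i$ and the remaining $1-w_j^N$. Its twisted motive is a sum of objects $\mathcal H(a',b';\psi^{-N})$. So Lemma 6.2 applies.

If $I$ is empty, this proves (4). Assume that $I$ is nonempty. Then $|I|\ge2$.

**Next, enlarge $Y$.** For $i\in I$ put $u_i'=u_iz_i$ and $y_i=u_i-u_i'$. For $i\notin I$ put $u_i'=u_i$. Then $Y$ is the open subset of
$$Y'=\{(u',y)\in\mathbb G_m^N\times\mathbb G_m^I:\ \textstyle\prod u_i'=\lambda,\ \sum u_i'+\sum y_i=1\}$$
where all $u_i'+y_i$ are nonzero. The unit extends to $Y'$ as $\Psi=\prod(u_i'/y_i)^{a_i}$.

Consider the stratum where $u_i'+y_i=0$ exactly for $i$ in a nonempty set $J\subset I$. It is
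$$\{(u_i)_{i\notin J}:u_i\ne0,\ \textstyle\sum u_i=1\}\times(\mathbb A^1\setminus\{0,1\})^{I\setminus J}\times\mathbb G_m^{|J|-1}.$$
The first factor is a hyperplane arrangement complement, so it is mixed Tate. The unit is a product of units on the middle factors. Hence $[Y',\Psi]\in\mathcal F$.

**Finally, extract $\Delta$.** Choose $i_0\in I$. Write $y=h\eta$, with $h\in\mathbb G_m$ and $\eta$ in the torus $\Theta=\{\eta\in\mathbb G_m^I:\eta_{i_0}=1\}$. Since $\sum a_i\equiv0$, the unit is $u'^{a}\eta^{-a}$ up to an $N$-th power.

Enlarge $Y'$ to $Y''$ by allowing $h=0$. This adds $\Delta\times\Theta$. Its twisted motive is zero, because $\eta^{-a}$ is a character of $\Theta$ that is nontrivial modulo $N$. So $[Y'',u'^a\eta^{-a}]\in\mathcal F$.

Let $\Theta_0\subset\Theta$ be the locus $\sum\eta_i=0$, and put $\mathcal J=[\Theta_0,\eta^{-a}]$. All $a_i$ with $i\in I$ are nonzero modulo $N$. So $\mathcal J$ is a Jacobi-sum summand of a Fermat motive, which is finite-dimensional of rank one [SK]. By localization, $[\Theta\setminus\Theta_0,\eta^{-a}]\in\mathcal F$.

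The part of $Y''$ where $\sum\eta_i\ne0$ is $\{\prod u_i'=\lambda\}\times(\Theta\setminus\Theta_0)$, since there $h$ is determined by the other coordinates. Its twisted motive lies in $\mathcal F$. The remaining part is $\Delta\times\Theta_0\times\mathbb A^1$. Therefore
$$[\Delta,u^a]\otimes\mathcal J\in\mathcal F.$$
Since $\mathcal J$ has categorical dimension $\pm1$, the unit object is a summand of $\mathcal J\otimes\mathcal J^\vee$. This proves (4), and hence B(2). ∎

## 7. Proofs of Theorem C and Corollary E

**Proof of Theorem C.** Finite-dimensionality is B(2). Put $w=N-2$. Let $V_\psi$ be the part of the primitive cohomology $H^w_{\rm prim}(X_\psi)$ fixed by $\{\zeta\in\mu_N^N:\prod\zeta_i=1\}$. It contains the holomorphic $w$-form.

The space $V_\psi$ has rank $N-1$. Its geometric monodromy group is $Sp_{N-1}$ for $N$ odd and $O_{N-1}$ for $N$ even [BH], [Ka2, §8]. For $\psi\in\mathbb Q$ outside a thin set, the image of Galois on the $\ell$-adic realization contains the geometric monodromy [Se, §10.6].

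Suppose that for such a $\psi$ the motive of $X_{\psi,\mathbb C}$ is of abelian type. Let $\mathfrak g$ be the Lie algebra of the Mumford–Tate group of $V_\psi$. It is a subquotient of $\mathrm{End}\,H^1$ of an abelian variety. So its Hodge types are among $(-1,1)$, $(0,0)$ and $(1,-1)$.

By Deligne's theorem [De, Theorem 2.11 and Proposition 2.9], the Hodge tensors of $V_\psi$ are absolute Hodge, and are fixed by an open subgroup of Galois. Hence $\mathfrak g$ contains $\mathfrak{sp}(V_\psi)$ for $N$ odd and $\mathfrak{so}(V_\psi)$ for $N$ even.

For $N$ odd, $\mathfrak{sp}(V_\psi)=\mathrm{Sym}^2V_\psi(w)$ has a component of type $(w,-w)$, and $w\ge3$.

For $N$ even, $\mathfrak{so}(V_\psi)=\wedge^2V_\psi(w)$. By Hodge symmetry there is a vector of type $(p,w-p)$, with $p\ge w/2\ge2$, that is independent of the holomorphic form. Their wedge product has type $(p,-p)$.

Both cases contradict the restriction on the Hodge types of $\mathfrak g$. ∎

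**Proof of Corollary E.** We use the Frobenius argument of Soulé, Geisser and Kahn; see [Kah].

Let $M$ be a finite-dimensional Chow–Künneth summand of $h(X)$, with cohomology in degree $e$. Let $P\in\mathbb Q[T]$ be the characteristic polynomial of Frobenius on that cohomology. Then $P(\mathrm{Fr})$ is homologically trivial on $M$, hence nilpotent [Ki, Proposition 7.5].

Frobenius acts on $H^i(M,\mathbb Q(j))$ by $q^j$. By the Weil conjectures, $P(q^j)\ne0$ unless $e=2j$. So these groups vanish unless $e=2j$.

For an odd-dimensional hypersurface, the summands of even degree are Tate motives. For a surface, the summands of degrees 0 and 4 are Tate motives, and $H^i(X,\mathbb Q(1))=0$ for $i\ne2$. In both cases $H^i(X,\mathbb Q(j))=0$ for $i\ne2j$. Equivalently, $K_m(X)_{\mathbb Q}=0$ for $m>0$.

Now let $X\to\mathbb P^1$ be a smooth projective model of $E$, with closed fibres $X_v$. There is an exact sequence
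$$K_m(X)\to K_m(E)\to\bigoplus_vK'_{m-1}(X_v).$$
For any curve over a finite field, $K'_l$ is torsion for $l\ge2$. This follows from the same Frobenius argument for smooth projective curves, together with localization. Hence $K_m(E)_{\mathbb Q}=0$ for $m\ge3$.

If $i\le0<j$, then $H^i(E,\mathbb Q(j))$ is a summand of $K_{2j-i}(E)_{\mathbb Q}$. We have $2j-i\ge3$ except when $(i,j)=(0,1)$, and $H^0(E,\mathbb Q(1))$ is always zero. ∎
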